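# The ferromagnetic Potts model is tractable almost up to the order–disorder threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Approximating the partition function of the ferromagnetic $q$-state Potts model on graphs of maximum degree $\Delta$ is #BIS-hard above the order–disorder point $\beta_o(q,\Delta)$. We give a deterministic FPTAS and a polynomial-time sampler on all such graphs for $\beta\le\beta_o-O(\Delta^{-2}\log\Delta)$, uniformly in $q\ge3$. This determines the computational threshold asymptotically. It also proves the conjectured tractability of the whole tree uniqueness regime for all but finitely many pairs $(q,\Delta)$. Finally, for every $q,\Delta\ge3$, we show that $\beta_o$ is exactly the point at which long-range order first becomes possible on graphs of maximum degree $\Delta$.

## 1. Introduction

Let $q,\Delta\ge3$ be integers, and let $\mathcal G_\Delta$ be the class of finite simple graphs of maximum degree at most $\Delta$. The Potts measure on $G=(V,E)$ at inverse temperature $\beta>0$ is

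$$\mu_G(\sigma)=\frac1{Z_G}\exp\Big(\beta\sum_{uv\in E}\mathbf 1\{\sigma_u=\sigma_v\}\Big),\qquad \sigma\in[q]^V .$$

For fixed $q$ and $\beta$, call the model **tractable** on a class of graphs if there are two algorithms with running time polynomial in $|V|/\varepsilon$:

- a deterministic one that computes $Z_G$ to relative error $\varepsilon$ (an FPTAS);
- a randomized one that samples from $\mu_G$ to total variation error $\varepsilon$.

The tree uniqueness threshold $\beta_u$ and the larger order–disorder threshold $\beta_o$ are

$$\beta_u=\ln\Big(1+\inf_{y>1}\frac{(y-1)(y^{\Delta-1}+q-1)}{y^{\Delta-1}-y}\Big),\qquad \beta_o=\ln\frac{q-2}{(q-1)^{1-2/\Delta}-1}.$$

Galanis, Štefankovič, Vigoda and Yang [14] proved that approximating $Z_G$ on $\mathcal G_\Delta$ is #BIS-hard for $\beta>\beta_o$. Efficient algorithms on $\mathcal G_\Delta$ are conjectured to exist for all $\beta<\beta_u$ [6, 10]. Both this conjecture and the location of the computational threshold have remained open.

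### Best previous results

- **Fixed $q$.** The best bounds we know on general graphs come from Dobrushin-type couplings [5, 7]. As Blanca, Gheissari, Park and Zhang noted in November 2026 [6], these do not reach $\beta_u$. For $q=3$ and large $\Delta$ they give $\beta\Delta<2+o(1)$, whereas $\Delta\beta_u\to2.745\ldots$ and $\Delta\beta_o\to4\ln2=2.772\ldots$.
- **Large $q$ and large $\Delta$.** Carlson, Davies, Fraiman, Kolla, Potukuchi and Yap [10] reach $(1-\varepsilon)\beta_o$ when both $q\ge q_0(\varepsilon)$ and $\Delta\ge\Delta_0(\varepsilon)$. They deduce the uniqueness conjecture when both parameters are large.
- **$q$ superexponential in $\Delta$.** Borgs et al. [8] reach $\frac{3\ln q}{2\Delta}$, and Coulson et al. [11] reach $(1-\varepsilon)\beta_o$.
- **Special graphs.** Glauber dynamics mixes rapidly on random regular graphs for $\beta<\beta_u$ [6], and slowly above $\beta_u$ [9]. Further algorithms assume expansion, low threshold rank or high girth [10, 17, 21].

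### New results

**Theorem 1.** There is an absolute constant $C_0$ such that, for all $q,\Delta\ge3$, the model is tractable on $\mathcal G_\Delta$ whenever

$$0<\beta\le\beta_o-\gamma,\qquad \gamma=C_0\min\Big\{\frac{\ln\Delta}{\Delta^2},\ (q-1)^{-2/(5\Delta)}\Big\}.$$

Since $\beta_o\ge\frac2\Delta\ln(q-1)$, the relative distance to the hardness threshold is $O\big(\frac{\ln\Delta}{\Delta\ln q}\big)$. It tends to zero as soon as *either* parameter grows. For $q=3$, the constant $2$ above improves to $4\ln2$, which is optimal unless #BIS has an FPRAS. For fixed $\Delta$ and $q\to\infty$, even the additive gap tends to zero.

**Corollary 2.** For all but finitely many pairs $(q,\Delta)$ we have $\beta_u<\beta_o-\gamma$. For these pairs the model is tractable on $\mathcal G_\Delta$ throughout the uniqueness regime, and strictly beyond it.

The next theorem has no error term and no exceptional pairs. Define the correlation matrix

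$$\tau_G(u,v)=\frac{q\,\mu_G(\sigma_u=\sigma_v)-1}{q-1}.$$

**Theorem 3.** Let $q,\Delta\ge3$ and $0<\beta<\beta_o$.

1. Every $G\in\mathcal G_\Delta$ satisfies $\displaystyle\|\tau_G\|_{2\to2}\le\frac{150\,q}{\Delta^2(\beta_o-\beta)^2}$.
2. The model is tractable on the class of all subgraphs of vertex-transitive graphs in $\mathcal G_\Delta$.

The range in part 1 is sharp. Random regular graphs are ordered for $\beta>\beta_o$ [9, 14], so their norm is of order $|V|$.

**What is not proved.** On arbitrary graphs, tractability in the window $(\beta_o-\gamma,\beta_o]$ remains open. The constant $C_0$ is not optimized, so Theorem 1 says nothing about small pairs such as $(3,3)$. We make no claim about the mixing time of Glauber dynamics.

### The idea

Kovchegov and Otto [19] observed that a coupling need not contract everywhere. If one copy is stationary, large deviations confine it near the equilibrium macrostate, and contraction is needed only there. Their second copy is arbitrary, so their method stops when metastable states appear.

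We apply their principle to two copies that are *both* in equilibrium, with small fields favouring different colours. Metastable states then contribute only their small equilibrium weight. On a general graph, we replace their global large deviation principle by a bound for a single neighbourhood. That bound comes from comparing one colour class with an Ising model whose field changes sign exactly at $\beta_o$. This Ising model is the rank-two approximation of Bencs, Borbényi and Csikvári [4].

Section 5 carries this out and shows that large clusters are unlikely. Section 4 improves "unlikely" to exponential tails, and Section 3 turns exponential tails into algorithms. Section 7 proves Theorem 3 by a finer comparison with a height function.

## 2. Preliminaries

Put $B=e^\beta$, $w=B-1$ and $p=1-1/B$. For $\omega\subseteq E$, let $c(\omega)$ be the number of components (clusters) of $(V,\omega)$. Then

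$$Z_G=Z_G(q,w)=\sum_{\omega\subseteq E}w^{|\omega|}q^{c(\omega)}.$$

The random-cluster measure $\phi_G$ gives $\omega$ probability proportional to its summand. Edges in $\omega$ are *open*, and $C_v$ is the vertex set of the cluster of $v$. Colouring the clusters independently and uniformly produces $\mu_G$, so $\tau_G(u,v)=\phi_G(u\leftrightarrow v)$.

We use the following standard facts.

- **Monotonicity** [16]. The conditional probability that an edge is open is increasing in the states of any set of conditioned edges. Increasing functions are positively correlated (FKG). The measure increases stochastically when edges are added or their weights are raised.
- **Holley's criterion** [16]. Let $\nu_1,\nu_2$ be positive measures on subsets $R\subseteq V$. Suppose that $\nu_1(v\in R\mid R\setminus v=U)\le\nu_2(v\in R\mid R\setminus v=U')$ for all $v$ and all $U\subseteq U'$. Then $\nu_2$ stochastically dominates $\nu_1$.
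- **Griffiths and GHS** [15]. In a ferromagnetic Ising model with nonnegative fields, expectations of products of spins are nonnegative, and nondecreasing in every coupling and field. Each $\mathbb E s_u$ is a concave function of a uniform field $H\ge0$.
- **OSSS for monotonic measures** [12], in the form of [18, §2]. Let $f,g$ be $\{0,1\}$-valued, with $f$ increasing. If a decision tree computes $g$ and queries coordinate $e$ with probability $\delta_e$, then $|\mathrm{Cov}(f,g)|\le\sum_e\delta_e\,\mathrm{Cov}(f,\omega_e)$.

Every graph in $\mathcal G_\Delta$ is a subgraph of a $\Delta$-regular graph. Upper bounds on connection probabilities therefore need only be proved for regular graphs.

For a class $\mathcal G\subseteq\mathcal G_\Delta$ closed under subgraphs, define

$$\Psi_k(\beta)=\sup_{G\in\mathcal G,\ v}\phi_G(|C_v|\ge k),\qquad\theta(\beta)=\lim_{k\to\infty}\Psi_k(\beta).$$

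Finally, set

$$r=q-1,\qquad A=1+\frac wr,\qquad J=\tfrac14\ln(AB),\qquad K=J\Delta,\qquad h=\tfrac12\ln r-\tfrac\Delta4\ln\frac BA .$$

The ratio $B/A$ increases with $\beta$ and equals $r^{2/\Delta}$ at $\beta_o$, so $h(\beta_o)=0$. For $\beta\le\beta_o$,

$$\frac{d}{d\beta}\ln\frac BA=1-\frac B{rA}\ge1-r^{2/\Delta-1}\ge1-2^{-1/3}>\frac15 .$$

Hence

$$h(\beta)\ge\frac\Delta{20}(\beta_o-\beta)\qquad(0\le\beta\le\beta_o).\tag{1}$$

By AM–GM, $A\ge B^{1/r}$. Thus $4J\ge\beta\frac{r+1}r$ and $\ln\frac BA\le\beta\frac{r-1}r$. Writing $K_x=\frac{(x+1)\ln x}{2(x-1)}$, we obtain, for $\beta\le\beta_o$,

$$p\Delta\le\beta\Delta\le\frac{4rK}{r+1},\qquad K\ge K_r-3h,\qquad\Delta\beta_o\ge\frac{2r\ln r}{r-1}.\tag{2}$$

## 3. Exponential tails imply tractability

**Proposition 4.** Let $\mathcal G\subseteq\mathcal G_\Delta$ be closed under subgraphs. If $\Psi_k(\beta)$ decays exponentially in $k$, then the model is tractable on $\mathcal G$ at $\beta$.

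Related analyticity results on $\mathbb Z^d$ are proved by coarse-graining in [22, 23]. Our proof combines a standard exploration coupling with a Dobrushin-style induction on ratios, and uses no geometry.

*Proof.* Let $w_0=e^\beta-1$.

**Step 1: a coupling.** Fix $0<w\le w_0$, a graph $G\in\mathcal G$ and an edge $e=xy$. We couple $\omega\sim\phi_G$ with $\omega'\sim\phi_{G-e}=\phi_G(\cdot\mid e\text{ closed})$.

First reveal $e$. Then repeatedly reveal an edge that has an endpoint joined to $\{x,y\}$ by revealed $\omega$-open edges. Sample its two states from their conditional laws, using a common uniform variable. Monotonicity keeps $\omega'\subseteq\omega$.

The process ends when all edges meeting $S=C_x(\omega)\cup C_y(\omega)$ have been revealed. The edges leaving $S$ are closed in both configurations. So, given what has been revealed, both configurations have law $\phi_{G-S}$ on the remaining graph.

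Let $a$ and $b$ count the revealed open edges of $\omega$ and $\omega'$, and put $T=\Delta|S|$. Then $b\le a\le T$. By the hypothesis and monotonicity, there are $\kappa>0$ and $M<\infty$, independent of $G,e,w$, with $\mathbb Ee^{3\kappa T}\le M$.

For complex $\zeta$, let $F(G)=\phi_G[\zeta^{|\omega|}]=Z_G(q,w\zeta)/Z_G(q,w)$. The coupling gives

$$F(G)-F(G-e)=\mathbb E\big[(\zeta^a-\zeta^b)F(G-S)\big].\tag{3}$$

**Step 2: absence of zeros.** Put

$$\delta=1-e^{-\kappa},\qquad\rho=\min\{\kappa,\delta\kappa/M\},\qquad w_1=\min\{w_0,\delta^2/(8\Delta M)\}.$$

Suppose that either (i) $0<w\le w_0$ and $|\zeta-1|\le\rho$, or (ii) $w=w_1$ and $|\zeta|\le1$. We prove by induction on the number of edges that $F(G)\ne0$ and $|F(G)/F(G-e)-1|\le\delta$ for every edge $e$.

Edgeless graphs have $F=1$, and isolated vertices do not affect $F$. Up to isolated vertices, $G-S$ is obtained from $G-e$ by deleting at most $T$ edges. The induction hypothesis therefore gives $|F(G-S)|\le e^{\kappa T}|F(G-e)|$. By (3),

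$$\Big|\frac{F(G)}{F(G-e)}-1\Big|\le\mathbb E\big[|\zeta^a-\zeta^b|\,e^{\kappa T}\big].$$

In case (i), $|\zeta^a-\zeta^b|\le\rho T(1+\rho)^T\le(\rho/\kappa)e^{2\kappa T}$. The right side is then at most $\rho M/\kappa\le\delta$.

In case (ii), $|\zeta^a-\zeta^b|\le2\cdot\mathbf 1\{a\ge1\}$. The event $a\ge1$ needs an open edge at $x$ or $y$, so it has probability at most $2\Delta w_1$. By Cauchy–Schwarz, the right side is at most $2(2\Delta w_1M)^{1/2}\le\delta$.

Since $\delta<1$, the induction is complete. So there is a complex neighbourhood $\mathcal U$ of $[0,w_0]$ on which no $Z_G(q,\cdot)$ with $G\in\mathcal G$ vanishes.

**Step 3: counting.** We use the method of Barvinok [3, §2.2] and Patel–Regts [20]. Let $n=|V|$ and $P(w)=q^{-n}Z_G(q,w)$, so that $P(0)=1$.

There is a fixed polynomial $\psi$, with $\psi(0)=0$ and $\psi(1)=w_0$, that maps a disc about $0$ of radius greater than $1$ into $\mathcal U$ [3, Lemma 2.2.3]. The polynomial $P\circ\psi$ has degree $O(n)$ and no zeros in that disc. Hence $m=O(\log(n/\varepsilon))$ Taylor coefficients of $\ln P$ determine $\ln P(w_0)$ to error $\varepsilon$.

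To compute them, let $L(D)$ be the series $\ln P$ for the graph $(V,D)$, and put

$$\hat L(D)=\sum_{D'\subseteq D}(-1)^{|D\setminus D'|}L(D').$$

Then $L(E)=\sum_{D\subseteq E}\hat L(D)$. Since $L$ is additive over vertex-disjoint edge sets, $\hat L(D)=0$ unless $D$ is connected. If each edge has its own variable, $\hat L(D)$ consists of the monomials with support exactly $D$, so $\hat L(D)=O(w^{|D|})$.

Thus only connected sets of at most $m$ edges matter. They can be listed in time $n\Delta^{O(m)}$, and each is processed in time $2^{O(m)}$.

**Step 4: sampling.** For a connected subgraph $(S,D)$ containing $v$, the probability that it is the open cluster of $v$ equals $qw^{|D|}Z_{G-S}/Z_G$. Given this event, the rest of the configuration has law $\phi_{G-S}$.

Up to probability $O(\varepsilon/n)$ we may assume $|S|=O(\log(n/\varepsilon))$, which leaves polynomially many candidates. Estimate their probabilities by Step 3 to relative error $O(\varepsilon/n)$, draw one, and continue in $G-S$. There are at most $n$ rounds. Finally, colour the clusters uniformly. ∎

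## 4. Small $\theta$ implies exponential tails

The next proposition is a quantitative form of Hutchcroft's sharpness argument [18], made uniform over a class of graphs.

**Proposition 5.** Suppose that $\theta(\beta_1)<\delta\le1/8$ and $0<\beta\le\beta_1-20\delta\ln(1/\delta)$. Then $\Psi_k(\beta)$ decays exponentially in $k$.

*Proof.* For real $k\ge1$, let $M_k=\sup_{G,v}\phi_G[1-e^{-|C_v|/k}]$. It increases with $\beta$, decreases with $k$, and satisfies

$$M_k\le\Psi_j+j/k.\tag{4}$$

Mark each vertex independently with probability $1-e^{-1/k}$. The joint law of edges and marks is monotonic. Let $f=\mathbf 1\{|C_v|\ge k\}$, and let $g$ indicate that $C_v$ contains a mark.

Compute $g$ by reading all the marks and then exploring the clusters of the marked vertices. Each edge is queried with probability at most $2M_k$, and the marks are independent of $f$. The OSSS inequality gives

$$(1-e^{-1}-M_k)\,\phi_G[f]\le\mathrm{Cov}(f,g)\le2M_k\sum_e\mathrm{Cov}(f,\omega_e).$$

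Also $\frac d{d\beta}\phi_G[f]=p^{-1}\sum_e\mathrm{Cov}(f,\omega_e)$. Integrating, we get for $0\le s<b$

$$M_k(b)\le\eta\le\tfrac18\quad\Longrightarrow\quad\Psi_k(b-s)\le e^{-s/(4\eta)}.\tag{5}$$

By (4), there is $k_0$ with $M_{k_0}(\beta_1)\le\delta$. Define

$$\delta_j=\delta^{2^j},\qquad k_{j+1}=k_j\delta_j^{-3},\qquad b_0=\beta_1,\qquad b_{j+1}=b_j-12\delta_j\ln(1/\delta_j).$$

Successive decrements of $b_j$ have ratio $2\delta_j\le1/4$. So $b_\infty=\lim b_j\ge\beta_1-16\delta\ln(1/\delta)$.

If $M_{k_j}(b_j)\le\delta_j$, then (5) gives $\Psi_{k_j}(b_{j+1})\le\delta_j^3$, and (4) gives $M_{k_{j+1}}(b_{j+1})\le2\delta_j^3\le\delta_{j+1}$. Hence $M_{k_j}(b_j)\le\delta_j$ for all $j$. Since $k_{j+1}\le k_0\delta_j^{-6}$, it follows that $M_k(b_\infty)\le(k_0/k)^{1/6}$ for all $k\ge k_0$.

Let $s=2\delta\ln(1/\delta)$. By (5), $\Psi_k(b_\infty-s)$ decays at least as fast as $e^{-ck^{1/6}}$ for some $c>0$. So the expected cluster sizes at $b_\infty-s$ are bounded by some $\chi<\infty$, and $M_k(b_\infty-s)\le\chi/k$. A last application of (5) gives $\Psi_k(b_\infty-2s)\le e^{-sk/(4\chi)}$ for $k\ge8\chi$. ∎

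## 5. Contraction near equilibrium

In Sections 5 and 6 we take $\mathcal G=\mathcal G_\Delta$, and $G$ is $\Delta$-regular.

### 5.1 The coupling and the Ising comparison

Fix $z>1$. Add a ghost vertex $\mathfrak g$, joined to every vertex by an edge of weight $z-1$. Let $\mathbb P$ be the random-cluster measure on the enlarged graph.

Colouring the ghost's cluster with colour $1$ or with colour $2$ couples two Potts measures, with fields favouring these two colours. The two copies disagree at $v$ exactly when $v\leftrightarrow\mathfrak g$.

The restriction of $\mathbb P$ to $E$ dominates $\phi_G$. Given this restriction, a cluster of size $k$ is joined to $\mathfrak g$ with probability $(z^k-1)/(z^k+r)$, which increases to $1$ with $k$. So for every $z>1$,

$$\theta(\beta)\le\sup_{G,v}\mathbb P(v\leftrightarrow\mathfrak g).\tag{6}$$

For any fixed $k$, the supremum may be restricted to connected regular graphs with at least $k$ vertices, since smaller components do not contribute to $\theta$.

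Colour the ghost's cluster red, and colour every other cluster red independently with probability $1/q$. Let $R\subseteq V$ be the red set, and let $e(R)$ count the edges of $G$ inside $R$. Summing over edge configurations gives

$$\mathbb P(R)\propto z^{|R|}B^{e(R)}Z_{G-R}(r,w).$$

Given $R$, the edges inside $R\cup\{\mathfrak g\}$ are independent. Ordinary edges are open with probability $p$, and ghost edges with probability $1-1/z$.

Put $s_v=-1$ on $R$ and $s_v=+1$ elsewhere, and let $Y_v=\Delta^{-1}\sum_{u\sim v}s_u$. Define the Ising measure

$$\nu(s)\propto\exp\Big(J\sum_{uv\in E}s_us_v+H\sum_vs_v\Big),\qquad H=h-\tfrac12\ln z.$$

**Lemma 6.** We have $\mathbb P(v\in R\mid R\setminus v)\le\frac12\big(1-\tanh(H+KY_v)\big)$. Consequently $R$ is stochastically dominated by the set of minus spins under $\nu$.

*Proof.* Suppose that $v\notin U$ has $d$ neighbours in $U$. Adding $v$ as an isolated vertex multiplies the weight of a configuration on $U$ by $r$. Opening $j$ of its $d$ edges multiplies the weight by at least $(w/r)^j$. Hence

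$$Z_{G[U\cup v]}(r,w)\ge rA^d\,Z_{G[U]}(r,w).$$

The vertex $v$ has $N=\Delta(1-Y_v)/2$ red neighbours. Its conditional odds of being red are therefore at most

$$\frac{zB^N}{rA^{\Delta-N}}=e^{-2(H+KY_v)}.$$

These are the conditional odds of $s_v=-1$ under $\nu$, and they increase with the minus set. Holley's criterion applies. ∎

### 5.2 The contraction factor

For $K>1$, let $m(K)$ be the positive solution of $m=\tanh(Km)$. The function $x\mapsto K_x$ increases from $1$ to $\infty$ on $(1,\infty)$, and

$$m(K_x)=\frac{x-1}{x+1},\qquad K_2=1.0397\ldots.$$

Write $\bar K=\min\{K,2\}$ and $\bar m=m(\bar K)$.

**Lemma 7.** There is an absolute constant $\xi\in(0,0.009)$ such that, whenever $r\ge2$ and $K\ge K_r-\xi$,

$$\Gamma:=\frac{2rK}{r+1}\Big(1-\tanh\big(K(\bar m-2\xi)\big)\Big)\le0.95.$$

*Proof.* If $K\ge2$, then $\bar m>0.95$, so $\Gamma\le4Ke^{-1.8K}\le8e^{-3.6}<0.22$.

Next take $\xi=0$ and $K_r\le K\le2$. Write $K=K_x$ with $x\ge r\ge 2$. Then

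$$\Gamma=\frac r{r+1}\cdot\frac{2\ln x}{x-1}\le\frac{2x\ln x}{x^2-1}=\frac{\ln x}{\sinh(\ln x)}\le\frac43\ln2<0.93.$$

The set $\{(r,K,\xi):r\ge2,\ 0\le\xi\le0.009,\ K_r-\xi\le K\le2\}$ is compact, and $\Gamma$ is continuous on it. So the bound $0.95$ holds for all sufficiently small $\xi$. ∎

### 5.3 Large deviations in one neighbourhood

**Lemma 8.** There is an absolute constant $L$ such that, if $K\ge1.03$ and $H\Delta\ge2L$, then for every $v$,

$$\nu(Y_v<\bar m-2\xi)\le e^{-\xi H\Delta/2}.$$

*Proof.* Let $m_0=\bar m-\xi\in(0,\bar m)$, so that $\tanh(\bar Km_0)>m_0$. By compactness we can choose $L$, uniformly in $\bar K\in[1.03,2]$, so that

$$f(y)=\tanh(\bar Ky)-2y/L$$

satisfies $f(m_0)>m_0$ and $f(1)>m_0$. As $f$ is concave on $[0,1]$ and $f(0)=0$,

$$f(y)>\min\{y,m_0\}\qquad(0<y\le1).\tag{7}$$

Consider first the Ising model with coupling $\bar K/\Delta$ and uniform field $H'=H/2$. Put $m_u=\mathbb Es_u>0$ and $y_v=\mathbb EY_v$. The magnetization vanishes at zero field, so GHS gives

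$$\sum_x\mathrm{Cov}(s_u,s_x)=\frac{\partial m_u}{\partial H'}\le\frac{m_u}{H'}.$$

All covariances are nonnegative, so $\mathrm{Var}\,Y_v\le y_v/(H'\Delta)\le y_v/L$. Since $|\tanh''|\le1$ and $\bar K\le2$,

$$m_v=\mathbb E\tanh(H'+\bar KY_v)\ge\tanh(\bar Ky_v)-2\,\mathrm{Var}\,Y_v\ge f(y_v).$$

At a vertex minimizing $m_v$ we have $y_v\ge m_v$, so (7) forces $m_v>m_0$. Thus every magnetization in this model exceeds $m_0$.

Now tilt $\nu$ by $e^{-\lambda\Delta Y_v}$, where $0\le\lambda\le H/2$. In the tilted model all fields are at least $H/2$, and the coupling is at least $\bar K/\Delta$. By Griffiths' inequality, $Y_v$ has mean at least $m_0$ there. Therefore

$$\frac d{d\lambda}\ln\nu\big[e^{-\lambda\Delta Y_v}\big]\le-\Delta m_0.$$

Integrate up to $\lambda=H/2$ and apply Markov's inequality. ∎

### 5.4 Contraction plus large deviations

**Proposition 9.** If $2L/\Delta<h(\beta)\le\xi/3$, then $\theta(\beta)\le20e^{-\xi h\Delta/2}$.

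*Proof.* By (2), $K\ge K_r-\xi\ge1.03$. Take $z>1$ so close to $1$ that $H\Delta\ge2L$.

Call $v$ *good* if $Y_v\ge\bar m-2\xi$. By Lemmas 6 and 8, $v$ fails to be good with probability at most $e^{-\xi H\Delta/2}$. If $v$ is good, then Lemma 6, inequality (2) and Lemma 7 give

$$p\,\mathbb P(v\in R\mid R\setminus v)\le\Gamma/\Delta\le0.95/\Delta.\tag{8}$$

For $u\sim v$, let $D_u$ be the event that $u$ is joined to $\mathfrak g$ by an open path avoiding $v$. The probability $\mathbb P(D_u\mid R)$ depends only on $R\setminus v$, and

$$\mathbb P(uv\text{ open},\,D_u\mid R)=p\,\mathbf 1\{v\in R\}\,\mathbb P(D_u\mid R).$$

Whether $v$ is good also depends only on $R\setminus v$. Conditioning on $R\setminus v$ and using (8), we get

$$\mathbb P(v\text{ good},\,uv\text{ open},\,D_u)\le\frac{0.95}\Delta\,\mathbb P(u\leftrightarrow\mathfrak g).$$

If $v\leftrightarrow\mathfrak g$, then either the edge $v\mathfrak g$ is open, or some neighbour $u$ has $uv$ open and $D_u$ occurring. Hence $x=\max_v\mathbb P(v\leftrightarrow\mathfrak g)$ satisfies

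$$x\le(1-1/z)+e^{-\xi H\Delta/2}+0.95\,x.$$

Solve for $x$, apply (6), and let $z\downarrow1$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* By Proposition 4, it suffices to prove exponential tails. We do so in two ranges.

**First range.** Let $h_1=6\ln\Delta/(\xi\Delta)$. There is an absolute constant $\Delta_0>20$ such that $2L/\Delta<h_1\le\xi/3$ for all $\Delta\ge\Delta_0$.

For such $\Delta$, choose $\beta_1\in(0,\beta_o)$ with $h(\beta_1)=h_1$. This is possible because $h(0)\ge\frac12\ln2$. Proposition 9 gives $\theta(\beta_1)\le20\Delta^{-3}<\Delta^{-2}$, and (1) gives $\beta_o-\beta_1\le20h_1/\Delta$. Proposition 5 with $\delta=\Delta^{-2}$ yields exponential tails for

$$0<\beta\le\beta_o-\Big(\frac{120}\xi+40\Big)\frac{\ln\Delta}{\Delta^2},\qquad\Delta\ge\Delta_0.\tag{9}$$

**Second range.** Let $\Delta\ge3$ be arbitrary, let $\beta<\beta_o$, and take $z$ close enough to $1$ that $H>0$. In a connected graph with at least $k$ vertices, choose a subtree with $k$ vertices containing $v$. By Griffiths' inequality, deleting all other edges can only increase $\nu(s_v=-1)$.

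On the subtree, each edge has unequal spins with probability at most $\frac12(1-\tanh J)\le e^{-2J}\le e^{-\beta/2}$. The all-minus state has probability at most $e^{-2Hk}$. Since $v\leftrightarrow\mathfrak g$ implies $v\in R$, Lemma 6 and (6) give, as $z\downarrow1$,

$$\theta(\beta)\le ke^{-\beta/2}+e^{-2hk}.$$

Let $u=e^{-\beta_o/5}$, and suppose that $u$ is below a small absolute constant $u_0$. Take $\beta_1=\beta_o-u$ and $k=\lceil u^{-5/4}\rceil$. By (1), $h(\beta_1)\ge3u/20$, so

$$\theta(\beta_1)\le4u^{5/4}+\exp(-0.3\,u^{-1/4})<5u^{5/4}=:\delta.$$

For small $u_0$ we have $\delta\le1/8$ and $20\delta\ln(1/\delta)\le u$. Proposition 5 then gives exponential tails for $\beta\le\beta_o-2u$.

If instead $u\ge u_0$, then $\beta_o\le5\ln(1/u_0)\le C'u$ for an absolute constant $C'\ge2$, and the range (10) below is empty. So in every case exponential tails hold for

$$0<\beta\le\beta_o-C'e^{-\beta_o/5}.\tag{10}$$

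By (2), $e^{-\beta_o/5}\le r^{-2/(5\Delta)}$. This gives the second term in $\gamma$. The first term follows from (9) when $\Delta\ge\Delta_0$. When $3\le\Delta<\Delta_0$, it follows from (10) after enlarging $C_0$. ∎

*Proof of Corollary 2.* We have $\gamma/\beta_o\to0$ as $q+\Delta\to\infty$. It therefore suffices to show that $\limsup\beta_u/\beta_o<1$ along every sequence of each of the following two types. Write $d=\Delta-1$.

**Case 1: $q\to\infty$.** Take $y=(r\ln r)^{1/d}$ in the definition of $\beta_u$. Since $y\le\sqrt{r\ln r}$, Bernoulli's inequality gives

$$e^{\beta_u}\le1+(1+o(1))(y-1)\le y^{1+o(1)}.$$

So $\beta_u\le(1+o(1))\ln r/d\le(\frac34+o(1))\beta_o$, by (2).

**Case 2: $q$ is fixed and $\Delta\to\infty$.** Taking $y=x^{1/d}$ with $x>1$ fixed gives

$$\limsup\Delta\beta_u\le g(x):=\frac{(x+r)\ln x}{x-1}.$$

By (2), $\Delta\beta_o\ge g(r^2)$. Moreover

$$(\ln g)'(r^2)=\frac1{2r^2\ln r}-\frac1{r(r^2-1)}>0,$$

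because $r^2-1>2r\ln r$. So $g(x)<g(r^2)$ for $x$ slightly below $r^2$. ∎

## 7. Proof of Theorem 3

We split two of the colours into infinitely many levels. This can only increase correlations. The result is an integer height function whose potential is confining exactly when $\beta<\beta_o$.

The matrix $\tau_G$ is nonnegative and increases entrywise when edges are added, so we may assume that $G$ is $\Delta$-regular. Put $t=B/A>1$. Then

$$t^{\Delta/2}/r=e^{-2h}<1.\tag{11}$$

Name two colours $+$ and $-$, and identify the remaining $r-1$ colours with $\mathbb Z_r\setminus\{0\}$. In this section, $s_v=\pm1$ if $\sigma_v=\pm$, and $s_v=0$ otherwise. Thus $\mu_G[s_us_v]=\frac2q\tau_G(u,v)$.

For an edge $e=xy$, let $I_e=\mathbf 1\{s_x=s_y\ne0\}$. For $D\subseteq E$, let $I_D=\prod_{e\in D}I_e$.

### Step 1: a Griffiths-type inequality

We claim that

$$\mu_G[s_us_vI_D]\ge\mu_G[s_us_v]\,\mu_G[I_D].\tag{12}$$

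Condition on the random-cluster configuration $\omega$. Let $a$ and $b$ be the numbers of clusters of $\omega\cup D$ and of $\omega$, respectively, that contain an endpoint of an edge of $D$. Then

$$f(\omega):=\mathbb E[I_D\mid\omega]=2^aq^{-b}.$$

Opening an edge either leaves $a$ and $b$ unchanged, or lowers $b$ by one and $a$ by at most one. So $f$ is increasing.

We next show that

$$\mathbb E[s_us_vI_D\mid\omega]\ge\tfrac2q\,\mathbf 1\{u\leftrightarrow v\text{ in }\omega\}\,f(\omega).$$

If $u$ and $v$ lie in different clusters of $\omega\cup D$, the left side is zero, by exchanging $+$ and $-$ in one of those clusters. Otherwise it equals $\mathbb E[s_u^2I_D\mid\omega]$, which is either $f(\omega)$ or $\frac2qf(\omega)$. Now FKG gives (12).

### Step 2: splitting the two colours

Give each vertex an independent uniform sequence $X_v\in\mathbb Z_r^{\mathbb N}$. Let $\ell(X)\ge1$ be the position of the first nonzero digit of $X$, and let $i(X)$ be that digit. Each possible pair $(\ell,i)$ has probability $r^{-\ell}$. Define

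$$W(X,X')=\prod_{j\ge1}\Big[1+\frac wA\,\mathbf 1\{X_k=X'_k=0\ \ \forall k<j\}\Big(\mathbf 1\{X_j=X'_j\}-\frac1r\Big)\Big].$$

The $j$th factor equals $(1+w\mathbf 1\{X_j=X'_j\})/A$ for $j\le\min(\ell,\ell')$, and equals $1$ afterwards. Hence

$$B\,W(X,X')=t^{\min(\ell,\ell')}\big(1+w\mathbf 1\{(\ell,i)=(\ell',i')\}\big).\tag{13}$$

We claim that for every $D\subseteq E$,

$$c_D:=\mathbb E\prod_{xy\in D}\big(W(X_x,X_y)-1\big)\in[0,\infty).$$

Let $W_N$ be the product of the first $N$ factors of $W$. The functions $\mathbf 1\{X_k=0\}$ and $\mathbf 1\{X_j=X'_j\}-1/r$ are nonnegative combinations of characters of the finite group of digits. Hence so are $W_N-1$ and any product of such functions. Every such combination has nonnegative mean.

Moreover, $|W_N-1|\le t^{(\ell+\ell')/2}$. So the product over $D$ is bounded in absolute value by $\prod_vt^{\Delta\ell(X_v)/2}$, which is integrable by (11). Dominated convergence proves the claim.

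Define a probability measure by

$$\tilde\mu(\sigma,dX)\propto\mu_G(\sigma)\prod_{e=xy}\Big(1+I_e(\sigma)\big(W(X_x,X_y)-1\big)\Big)\,dX.$$

Its $\sigma$-marginal is proportional to $\mu_G(\sigma)\sum_Dc_DI_D(\sigma)$. By (12),

$$\tilde\mu[s_us_v]\ge\tfrac2q\tau_G(u,v).\tag{14}$$

### Step 3: the height function

Define the height $\eta_v=s_v\,\ell(X_v)\in\mathbb Z$. Define the label $i_v$ to be $i(X_v)$ if $s_v\ne0$, and $\sigma_v$ otherwise.

Under $\tilde\mu$, each vertex has weight $r^{-|\eta_v|}$. By (13), each edge $uv$ has weight

$$t^{(|\eta_u|+|\eta_v|-|\eta_u-\eta_v|)/2}\big(1+w\mathbf 1\{(\eta_u,i_u)=(\eta_v,i_v)\}\big).$$

This formula also covers the edges with $I_e=0$, for which the exponent vanishes. By regularity and (11),

$$\tilde\mu(\eta,i)\propto\prod_ve^{-2h|\eta_v|}\prod_{uv\in E}t^{-|\eta_u-\eta_v|/2}\big(1+w\mathbf 1\{(\eta_u,i_u)=(\eta_v,i_v)\}\big).\tag{15}$$

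Given the absolute heights and the labels, the nonzero signs form a ferromagnetic Ising model with zero field. Their conditional correlations are nonnegative, and nonzero heights have absolute value at least $1$. Therefore

$$\tilde\mu[\eta_u\eta_v]\ge\tilde\mu[s_us_v].\tag{16}$$

### Step 4: Gaussian domination

We use a classical bound [2, 13]. Let $\Lambda$ be a full-rank lattice in a Euclidean space, and give $y\in\Lambda$ probability proportional to $e^{-|y|^2/2}$. By Poisson summation, $\sum_ye^{-|y-c|^2/2}$ is maximal at $c=0$. So $\mathbb Ee^{\langle c,y\rangle}\le e^{|c|^2/2}$, and hence

$$\mathbb E\langle c,y\rangle^2\le|c|^2.\tag{17}$$

As in [1], we write the weights as mixtures of Gaussians. For a standard normal variable $\mathsf g$ and $a>0$,

$$e^{-a|x|}=\mathbb E\,e^{-mx^2/2},\qquad m=a^2/\mathsf g^2.$$

Apply this to every exponential factor in (15). This introduces random masses $m_v>0$ and conductances $c_e>0$.

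Also expand the last factor of (15) as a sum over sets $D$ of edges on which heights and labels must agree. Summing over the labels gives $(r-1)^{c(D)}$, which does not depend on $\eta$.

Given $D$, the masses and the conductances, $\eta$ is thus a centred discrete Gaussian on the lattice of integer vectors that are constant on the clusters of $D$. Its Euclidean norm is given by

$$|\eta|^2=\sum_vm_v\eta_v^2+\sum_{uv\in E}c_{uv}(\eta_u-\eta_v)^2.$$

For $x\in\mathbb R^V$, the functional $\eta\mapsto\sum_vx_v\eta_v$ has squared dual norm at most $\sum_vx_v^2/m_v$, by Cauchy–Schwarz.

Set $a=2h$. Given $\eta$, the law of $m_v$ is its original law tilted by $e^{-m_v\eta_v^2/2}$. Since $m^{-1}e^{-mx^2/2}=\int_{|x|}^\infty ye^{-my^2/2}\,dy$,

$$\mathbb E[m_v^{-1}\mid\eta]=e^{a|\eta_v|}\int_{|\eta_v|}^\infty ye^{-ay}\,dy=\frac{|\eta_v|}a+\frac1{a^2}.$$

Averaging (17) now gives

$$\tilde\mu\Big[\Big(\sum_vx_v\eta_v\Big)^2\Big]\le\sum_vx_v^2\Big(\frac{\tilde\mu[|\eta_v|]}a+\frac1{a^2}\Big).\tag{18}$$

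The number $\rho_v=\tilde\mu[\eta_v^2]^{1/2}$ is finite by (15). Taking $x$ to be the unit vector at $v$ gives $\rho_v^2\le\rho_v/a+1/a^2$, so $\rho_v\le2/a$. The right side of (18) is therefore at most $3\|x\|_2^2/a^2$.

Combining this with (14) and (16), we get for every $x\ge0$

$$\frac2q\,x^{\mathsf T}\tau_Gx\le\frac3{4h^2}\|x\|_2^2.$$

Since $\tau_G$ is symmetric and nonnegative, $\|\tau_G\|_{2\to2}\le3q/(8h^2)$. Inequality (1) now gives part 1.

### Step 5: part 2

If $G$ is vertex-transitive, all row sums of $\tau_G$ are equal, so $\phi_G[|C_v|]\le\|\tau_G\|_{2\to2}$. By monotonicity, the same bound on $\phi[|C_v|]$ holds in every subgraph of $G$.

So for the class of these subgraphs, $\theta(\beta_1)=0$ at every $\beta_1<\beta_o$. Given $\beta<\beta_o$, choose $\beta_1\in(\beta,\beta_o)$. Apply Proposition 5 with $\delta$ sufficiently small, and then Proposition 4. ∎
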